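# On exotic families of diffeomorphisms of aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Watanabe used Kontsevich's configuration space integrals to detect families of diffeomorphisms of even-dimensional discs. We prove that these families remain non-trivial when the disc is embedded in any compact orientable aspherical manifold, with no hypothesis on the fundamental group or the tangent bundle. We deduce that every compact aspherical smooth 4-manifold has a loop of diffeomorphisms of infinite order which is contractible as a loop of homeomorphisms. The proof adapts Yoshioka's method of decorated graphs. The error terms of Stokes' formula are absorbed by acyclic decorations on the vertices, together with a bar complex and Chen's iterated integrals.

## Introduction

For a compact smooth manifold $M$, let $\mathrm{Diff}(M)$ and $\mathrm{Homeo}(M)$ be the groups of diffeomorphisms and of homeomorphisms which fix a neighborhood of the boundary. A non-zero element of the kernel of
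$$\pi_i\mathrm{Diff}(M)\longrightarrow \pi_i\mathrm{Homeo}(M)$$
is called *exotic*. We study which manifolds have exotic elements, mainly in dimension four.

One source of such elements is gauge theory for families, starting with Ruberman [Rub]; see the survey [Kno]. Another is configuration space integrals. Kontsevich [Kon] associated characteristic classes of framed disc bundles with cocycles of a graph complex. Watanabe [Wat1, Wat2] proved that, for even $n\ge4$, the classes of trivalent cocycles are non-zero on homotopy groups. The resulting elements of $\pi_*\mathrm{Diff}(D^n)$ are exotic by the Alexander trick. They give exotic elements for an $n$-manifold $M$ if they survive under $\mathrm{Diff}(D^n)\to\mathrm{Diff}(M)$, and the problem is to decide whether they do.

Lin and Xie [LX] showed that $\mathrm{Diff}(M)\to\mathrm{Homeo}(M)$ is not rationally 2-connected for any compact orientable 4-manifold. This leaves open whether injectivity or surjectivity fails. For closed aspherical 4-manifolds, the first exotic diffeomorphisms were found recently by Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM], on particular examples. The diffeomorphisms of negatively curved manifolds studied by Budney and Gabai [BG] and by Niu [Niu] are topologically non-trivial, so they are not exotic. Watanabe's twisted theta invariant [Wat3] needs a parallelization and an acyclic local system. In high dimensions, Farrell and Hsiang [FH] computed $\pi_*\mathrm{Diff}(M)\otimes\mathbb Q$ for aspherical $M$, but only in the concordance stable range and under hypotheses on $\pi_1M$. As far as we know, no exotic element in any degree has been exhibited for the 4-torus or for a closed hyperbolic 4-manifold.

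In this paper we settle the problem for all aspherical 4-manifolds.

**Theorem 0.1 (Corollary 5.3).** Let $M$ be a compact aspherical smooth 4-manifold, orientable or not. Then the kernel of $\pi_1\mathrm{Diff}(M)\to\pi_1\mathrm{Homeo}(M)$ contains an element of infinite order.

More generally, all of Watanabe's classes survive in the orientable case. Let $\mathcal W_k$ be the space of trivalent graph cocycles with $2k$ vertices (Definition 1.1).

**Theorem 0.2 (Theorem 5.2).** Let $M$ be a compact aspherical smooth manifold of even dimension $n\ge4$. Assume that $M$ is orientable or that $k$ is even. Then the image of
$$\pi_{k(n-3)-1}\mathrm{Diff}(D^n)\longrightarrow\pi_{k(n-3)-1}\mathrm{Diff}(M)$$
has rank at least $\dim\mathcal W_k$. This image maps to zero in $\pi_*\mathrm{Homeo}(M)$.

The dimensions of $\mathcal W_k$ for $k=1,\dots,9$ are $0,1,0,0,1,0,0,0,1$; see [Wat1]. So an orientable aspherical 4-manifold also has exotic elements of infinite order in degrees 4 and 8.

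Both theorems come from a statement about arbitrary graph cocycles $W$. Write $K_W$ for the Kontsevich class of $W$, and $\delta$ for the operator which deletes an edge.

**Theorem 0.3 (Theorem 5.1).** Let $M$ be a closed oriented aspherical manifold of even dimension $n\ge4$. Let $W$ be a graph cocycle of degree $j$. Assume that $\chi(M)=0$ or that $\delta W$ is exact; the latter holds whenever $W$ is trivalent. If a framed disc bundle $\sigma$ over $S^j$ has finite order in $\pi_jB\mathrm{Diff}(M)$, then $K_W(\sigma)=0$.

Kontsevich's construction does not apply directly to $M$. There is no closed propagator on $M$, the integrals over the universal cover $\widetilde M$ need not converge, and $M$ need not be parallelizable.

We use an idea which Yoshioka [Yos] introduced for spaces of long embeddings modulo immersions. He does not try to prove that the error terms in Stokes' formula vanish. He records them as decorations on the vertices, taken from an acyclic complex which maps to the forms on a path space. A filtration argument shows that the cohomology of the graph complex is unchanged, and Chen's iterated integrals then give a cochain map.

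For an aspherical manifold, the role of the path space is played by $\widetilde M$. We cut off the propagator, so that all integrals converge, and record its differential in decorations by forms on $\widetilde M^V/\pi_1M$. Since $\widetilde M$ is acyclic, the resulting complex is quasi-isomorphic to its analogue for the tangent bundle, where cocycles can be written down. The remaining error terms are products. We cancel them with the bar complex and iterated integrals.

Several other ingredients are borrowed.

- A graph complex with a diagonal class in its differential, twisted by the integrals over a fixed manifold, appears in the work of Campos and Willwacher [CW].
- Cut-off propagators are standard in perturbative field theory [Cos].
- The deformation from $M$ to its tangent bundle is Connes' tangent groupoid [Con].
- Connections were used in place of framings by Axelrod and Singer [AS] and by Bott and Cattaneo [BC].
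- The Euler class term in Proposition 3.5 is the one expected from Khoroshkin and Willwacher [KW].
- Evaluating bar cocycles on homotopy groups goes back to Chen [Che] and Hain [Hai].

We obtain nothing about $\pi_0\mathrm{Diff}(M)$. We also do not claim that $K_W\neq0$ when $W$ is not trivalent.

Section 1 collects facts on graphs, hidden faces and bar complexes. Section 2 defines the decorated graph complex and its integrals. Section 3 compares it with the complex of the tangent bundle and constructs cocycles. Section 4 evaluates these cocycles on bundles supported in a disc. The main theorems are proved in Section 5.

## 1. Preliminaries for the decorated graph complex

Throughout, $n\ge4$ is even and coefficients are real. In fiber integrals the fiber directions come first. For fibers of even dimension, Stokes' formula reads $d\int\alpha=\int d\alpha-\int_\partial\alpha$.

### 1.1 The plain graph complex

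A *graph* is a non-empty finite graph without loops or multiple edges, with an ordering $f_1,\dots,f_l$ of its edges. We regard it as a monomial $o_{f_1}\cdots o_{f_l}$ in anticommuting symbols of degree $n-1$. Thus reordering the edges multiplies a graph by the sign of the permutation, and an operation which creates a double edge gives zero. Isomorphic graphs are identified. A graph with $l$ edges and $v$ vertices has degree $(n-1)l-nv$.

**Definition 1.1.** Let $G$ be the span of connected graphs, and let $G^{\ge r}$ be the span of those whose vertices all have valence at least $r$. Put
$$\partial\Gamma=\sum_i(-1)^{i-1}\,\Gamma/f_i,\qquad \delta\Gamma=\sum_{f_i\text{ not a bridge}}(-1)^{i-1}\,\Gamma\setminus f_i .$$
Then $\partial^2=0$ and $\partial\delta+\delta\partial=0$. The operator $\partial$ preserves $G^{\ge2}$ and $G^{\ge3}$.

A *graph cocycle* is an element $W\in G^{\ge3}$ with $\partial W=0$ whose graphs all have the same numbers of vertices and edges. We say that $\delta W$ is *exact* if it lies in $\partial G^{\ge2}$. We write $\mathcal W_k$ for the space of trivalent graph cocycles with $2k$ vertices. They have degree $k(n-3)$.

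For example, the complete graph $K_4$ spans $\mathcal W_2$. Its automorphisms permute the edges evenly, and each edge lies in a triangle.

**Lemma 1.2.**

1. If $W$ is a trivalent graph cocycle, then $\delta W$ is exact.
2. A graph cocycle of degree at most $2n-5$ is a multiple of $K_4$.

*Proof.* (1) Let $W\in\mathcal W_k$, where we may assume $k\ge2$. Then $\delta W$ is a cocycle of $G^{\ge2}$ with $2k$ vertices and first Betti number $k$. The inclusion $G^{\ge3}\subset G^{\ge2}$ is a quasi-isomorphism in first Betti number at least two [Wil, Proposition 3.4 and its proof]. A graph of $G^{\ge3}$ with first Betti number $k$ has at most $2k-2$ vertices. Hence $\delta W$ is exact.

(2) Put $k=l-v$ and $s=2l-3v\ge0$. The degree is $k(n-3)+s$. If $k\le2$, then $v\le4$ and the graph is $K_4$. If $k\ge3$, the degree exceeds $2n-5$ unless $n=4$, $k=3$ and $s=0$. In that case the graph is $K_{3,3}$ or the triangular prism. Each has an automorphism acting on the edges by three transpositions, so each is zero. ∎

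### 1.2 Hidden face integrals

Let $T\to Y$ be an oriented vector bundle of rank $n$, with sphere bundle $ST$. An *angular form* is an $(n-1)$-form $\psi$ on $ST$ which is invariant under the antipodal map, has fiber integral $1$, and whose differential is pulled back from $Y$.

A metric connection $\nabla$ determines an angular form $\psi_\nabla$, whose differential is minus the Euler form [Chr]. It is a universal polynomial in the unit vector $u$, in $\nabla u$ and in the curvature. For the trivial connection it is the round unit volume form $\psi_0$ of $S^{n-1}$.

**Definition 1.3.** Let $\gamma$ be a graph, not necessarily connected, with $v\ge2$ vertices and $l$ edges. Consider configurations of its vertices in a fiber of $T$, modulo translations and positive dilations. Each edge $f$ gives a direction map to $ST$, hence a form $\psi_f$. Define
$$z_\psi(\gamma)=\int\psi_{f_1}\wedge\dots\wedge\psi_{f_l}\ \in\ \Omega^{(n-1)l-nv+n+1}(Y).$$
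We call $\psi$ *$m$-admissible* if $z_\psi(\gamma)=0$ whenever $v\ge3$ and $l\le m$.

For $v=2$, the integral is $1$ if $\gamma$ is an edge and $0$ if it has no edge.

**Lemma 1.4.**

1. An angular form pulled back from a bundle over an $n$-manifold is $m$-admissible for all $m$.
2. Every $\psi_\nabla$ is $6$-admissible.
3. If $\psi$ is $m$-admissible and $\xi\in\Omega^{n-1}(Y)$, then $\psi+\xi$ is $m$-admissible.

*Proof.* Let $v\ge3$. We first recall Kontsevich's vanishing argument [Kon]. If $\gamma$ has a vertex of valence $0$ or $1$, the integrand is pulled back from a bundle with fibers of smaller dimension, so $z_\psi(\gamma)=0$. Suppose a vertex $x$ has exactly two neighbors $y,y'$. The involution $x\mapsto y+y'-x$ is defined almost everywhere and preserves the orientation. It exchanges two odd factors of the integrand, so again $z_\psi(\gamma)=0$.

We may therefore assume that all valences are at least three. Then $z_\psi(\gamma)$ has degree at least $(n-3)v/2+n+1>n$, which proves (1).

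If moreover $l\le6$, then $\gamma=K_4$ and the degree is the odd number $3n-5$. At a given point of $Y$, choose a frame in which the connection form vanishes. There $z_{\psi_\nabla}(\gamma)$ is a polynomial in the curvature, so its odd part is zero. This proves (2).

Finally $\xi\wedge\xi=0$, so $z_{\psi+\xi}(\gamma)=z_\psi(\gamma)+\sum_f\pm\,\xi\wedge z_\psi(\gamma\setminus f)$. This proves (3). ∎

### 1.3 Kontsevich's classes

A *framed disc bundle* $\sigma$ over $(S^j,b_0)$ is a smooth $D^n$-bundle with a vertical framing. It is trivialized near the boundary of the fibers and over $b_0$, and the framing is standard there. These bundles represent the elements of a group $\pi_jB\mathrm{Diff}^{fr}(D^n)$.

Attaching $\mathbb R^n\setminus D^n$ to each fiber gives an $\mathbb R^n$-bundle $\mathcal E$. Its fiberwise configuration spaces have compactifications in which points may collide or escape to infinity [AS, BT]. On the boundary of the two-point space there is a Gauss map to $S^{n-1}$. It is given by the framing along the diagonal and by the Euclidean structure at infinity.

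A *Kontsevich propagator* is a closed symmetric $(n-1)$-form $\omega^\infty$ on the two-point space whose boundary value is the pullback of $\psi_0$ by this map. For a graph cocycle $W=\sum W_\Gamma\,\Gamma$ of degree $j$, put
$$K_W(\sigma)=\int_{S^j}\ \sum_\Gamma W_\Gamma\int\omega^\infty_{f_1}\wedge\dots\wedge\omega^\infty_{f_l}.$$

**Theorem 1.5 (Kontsevich [Kon], Watanabe [Wat1, Wat2]).** The number $K_W(\sigma)$ does not depend on the propagator, and $K_W:\pi_jB\mathrm{Diff}^{fr}(D^n)\to\mathbb R$ is a homomorphism. If $W\in\mathcal W_k$ is non-zero, then $K_W\ne0$.

### 1.4 Bar complexes and Chen's iterated integrals

Let $\overline A$ be a $\mathbb Z$-graded commutative dg algebra without unit. Its bar complex is
$$\mathrm{Bar}(\overline A)=\bigoplus_{r\ge1}(s\overline A)^{\otimes r},$$
where $s$ lowers degrees by one. The differential is the sum of the internal differential and the operator $\mu$ which multiplies adjacent entries.

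**Theorem 1.6 (Chen [Che]).** Let $\overline I:\overline A\to\Omega(B)$ be a map of dg algebras whose values restrict to zero at $b_0\in B$. Let $\gamma:S\times[0,1]\to B$ be a smooth family of loops at $b_0$. With the standard signs,
$$J_\gamma[a_1|\dots|a_r]=\pm\int_{0\le t_1\le\dots\le t_r\le1}\gamma_{t_1}^*\overline I(a_1)\wedge\dots\wedge\gamma_{t_r}^*\overline I(a_r)$$
defines a cochain map $\mathrm{Bar}(\overline A)\to\Omega(S)$, natural in $S$.

The first Eulerian idempotent of $\mathbb Q[\mathfrak S_r]$ acts on words of length $r$. These idempotents commute with both parts of the differential, and the one for $r=1$ is the identity. Their image is the *Harrison complex* $\mathrm{Harr}(\overline A)\subset\mathrm{Bar}(\overline A)$.

**Theorem 1.7 (see [Lod, Sections 3.5, 4.2 and 4.5]).** If $\overline A=\bigoplus_{w\ge1}\mathrm{Sym}^w(U)$ as a graded algebra, then the $\mu$-homology of $\mathrm{Harr}(\overline A)$ is $sU$, placed in length one.

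## 2. The decorated graph complex

In Sections 2–4, $M$ is a closed oriented aspherical $n$-manifold with fundamental group $\pi$. We fix an integer $m\ge 6$, which will bound the number of edges.

### 2.1 Propagators with compact support

**Notation 2.1.** For a non-empty finite set $V$, put $M_V=\widetilde M^V/\pi$. We write $M_2$ when $|V|=2$. Since $\widetilde M$ is contractible, the diagonal $M\to M_V$ is a homotopy equivalence.

Choose a metric on $M$ which is Euclidean on an oriented coordinate ball centered at a point $p$. Rescale it so that this ball has radius at least $m+10$ and the injectivity radius exceeds $2$. Let $\psi$ be the angular form of the Levi-Civita connection, and put $e=d\psi\in\Omega^n(M)$.

Fix a smooth function $\rho:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and is supported in $[0,1)$. Identify a neighborhood of the diagonal in $M_2$ with $\{|u|<2\}\subset TM$ by
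$$(x,u)\mapsto(\exp_x(-u/2),\ \exp_x(u/2)).$$
Put
$$\omega_M=\rho(|u|)\,\psi,\qquad \tau=d\omega_M .$$
The form $\tau$ equals $e$ near the diagonal. So it is a smooth, closed, symmetric form with compact support on $M_2$.

Let $E\to B$ be a smooth bundle over a compact manifold, with closed oriented fibers. Let $h:E\to M$ be a smooth map which is a homotopy equivalence on each fiber. Write $E_V$ for the quotient by $\pi$ of the $V$-fold fiber product of $h^*\widetilde M$ over $B$. The induced map $h:E_V\to M_V$ is proper.

Let $\overline C_V(E)\to E_V$ be the fiberwise Fulton–MacPherson blow-up of the diagonals [AS]. This map is also proper. The fiberwise boundary of $\overline C_2(E)$ is the sphere bundle of the vertical tangent bundle $T^vE$.

**Definition 2.2.** A *propagator* for $(E,h)$ is a symmetric $(n-1)$-form $\omega$ with compact support on $\overline C_2(E)$, such that $d\omega=h^*\tau$ and its boundary value is an $m$-admissible angular form. We call $(h,\omega)$ a *marking* of $E$.

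By Lemma 1.4(1), the pair $(\mathrm{id},\omega_M)$ is a marking of $M$ over a point. We call it the *standard* marking.

**Lemma 2.3.** Let $(E,h)$ be given over $D^{j+1}$, and let $\psi'$ be an $m$-admissible angular form for $T^vE$. Then every propagator over $S^j$ with boundary value $\psi'$ extends to a propagator over $D^{j+1}$.

*Proof.* Consider the compactly supported forms on $\overline C_2(E)$ which restrict to zero over $S^j$ and whose boundary values are pulled back from $E$. They form a complex which computes $H_c^*(E_2,E_2|_{S^j})$. Indeed, this complex and the corresponding complex on $E_2$ both surject onto the relative forms on the diagonal. Both kernels compute the relative compactly supported cohomology of its complement.

The fibers of $E_2\to E$ are contractible oriented $n$-manifolds. Hence
$$H^n_c(E_2,E_2|_{S^j})\cong H^0(E,E|_{S^j})=0.$$
Choose any compactly supported extension $\omega'$ with boundary value $\psi'$. Then $d\omega'-h^*\tau$ is a cocycle of the complex above, so it equals $d\zeta$ for some $\zeta$ in that complex. Symmetrize $\omega'-\zeta$. Its boundary value has the form $\psi'+\xi$, which is $m$-admissible by Lemma 1.4(3). ∎

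### 2.2 The algebra of decorated graphs

**Definition 2.4.** A *decorated graph* is a pair $(\Gamma,\phi)$. Here $\Gamma$ is a graph whose components $\Gamma_1,\dots,\Gamma_w$ each have at most $m$ edges, and $\phi$ is a form on $\prod_iM_{V(\Gamma_i)}$. We regard the pair as the expression $o_{f_1}\cdots o_{f_l}\,\phi$. It is linear in $\phi$, is taken up to isomorphism, and has degree $\deg\Gamma+\deg\phi$.

Let $\overline A$ be the span of decorated graphs, and let $\mathcal C(M)$ be the span of the connected ones. Disjoint union and exterior product make $A=\mathbb R\oplus\overline A$ a graded commutative algebra.

Tensor products of these spaces are always completed, in the sense that $\Omega(Y)\otimes\Omega(Y')$ means $\Omega(Y\times Y')$. With this convention, $\overline A=\bigoplus_{w\ge1}\mathrm{Sym}^w\mathcal C(M)$.

All our operators are composed of $d$, pullbacks, products with fixed forms and properly supported fiber integrals. So they make sense with parameters and are continuous. Identities such as Theorem 1.6 therefore extend to the completions by density.

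**Definition 2.5.** Put
$$\mathcal D^\circ(\Gamma,\phi)=(-1)^l(\Gamma,d\phi)+\sum_{i=1}^l(-1)^{i-1}\Big((\Gamma/f_i,\ \phi|)+(\Gamma\setminus f_i,\ \tau_{f_i}\wedge\phi)\Big).$$
Here $\phi|$ is the restriction to the locus where the ends of $f_i$ coincide.

If $f_i$ is a bridge, it splits the vertex set of its component as $V=V'\sqcup V''$. We then sum $\tau_{f_i}\wedge\phi$ over the sheets of the covering $M_V\to M_{V'}\times M_{V''}$. This sum is locally finite because $\tau$ has compact support.

For a marked bundle $E\to B$, define
$$I(\Gamma,\phi)=\int\omega_{f_1}\wedge\dots\wedge\omega_{f_l}\wedge h^*\phi\ \in\ \Omega(B).$$
The integral is taken along the fiber product of the spaces $\overline C_{V(\Gamma_i)}(E)$ over $B$. The integrand has compact support, since $\omega$ does and each $\Gamma_i$ is connected.

**Proposition 2.6.** The pair $(A,\mathcal D^\circ)$ is a dg algebra, and $I:A\to\Omega(B)$ is a map of dg algebras.

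*Proof.* The operator $\mathcal D^\circ$ has two parts. The first is the derivation $\phi\mapsto d\phi$, $o_f\mapsto\tau_f$, which squares to zero. The second is the sum of the operators which remove a symbol $o_f$ and identify the ends of $f$. These anticommute with one another and with the derivation. Summation over sheets is transitive. It commutes with $d$, with restriction to a diagonal inside a component, and with multiplication by forms from the base of the covering. So $(\mathcal D^\circ)^2=0$.

The map $I$ is multiplicative by Fubini's theorem. For connected $\Gamma$, apply Stokes' formula. The differential of the integrand gives the terms with $d\phi$ and $\tau_f$.

On the face where a set of vertices collapses, integration over the infinitesimal configuration gives a factor $z_{\psi'}(\gamma)$. Here $\psi'$ is the boundary value of $\omega$, and $\gamma$ is the subgraph spanned by that set. By admissibility, only single edges contribute. They give the contraction terms. ∎

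### 2.3 The linear part and the bar complex

Let $\varepsilon:A\to\mathbb R$ be the integral for the standard marking. Let $\Sigma$ be the algebra automorphism of $A$ with $\Sigma(a)=a-\varepsilon(a)$ for $a\in\mathcal C(M)$. Put
$$\mathcal D=\Sigma^{-1}\mathcal D^\circ\Sigma,\qquad\overline I=I\circ\Sigma .$$
For connected $a$, the constant term of $\mathcal Da$ is $\varepsilon(\mathcal D^\circ a)=0$. So $\mathcal D$ preserves $\overline A$, and expanding the definition gives
$$\mathcal D=\mathcal D^\circ+P .$$

We call $P$ the *pruning operator*. It is a sum over the bridges $f$ and over the two sides $\Gamma''$ of each bridge. The corresponding term is obtained as follows.

- Replace $o_f$ by $\tau_f$, with the sign of Definition 2.5.
- Replace the symbols of the edges of $\Gamma''$ by the form $\omega_M$.
- Integrate the vertices of $\Gamma''$ over $\widetilde M$.

**Definition 2.7.** The *decorated graph complex* is $\mathcal C(M)$ with the differential $\mathcal D_1$ obtained from $\mathcal D$ by discarding disconnected graphs.

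Since $\mathcal D$ does not decrease the number of components, $\mathcal D_1^2=0$. If a marking is standard over $b_0$, then the values of $\overline I:(\overline A,\mathcal D)\to\Omega(B)$ restrict to zero at $b_0$. So Theorem 1.6 applies.

**Proposition 2.8.** The projection $\mathrm{Harr}(\overline A)\to s\,\mathcal C(M)$ onto words consisting of one connected graph is a surjective quasi-isomorphism.

*Proof.* Call the total number of components in a word its *weight*. The projection is a surjective cochain map, and its kernel is the part of weight at least two.

With the differential $\mu$ alone, the part of weight $w$ has the form $(L_w\otimes\mathcal C(M)^{\otimes w})_{\mathfrak S_w}$. Here $L_w$ is a finite-dimensional complex of $\mathfrak S_w$-modules which does not depend on $\mathcal C(M)$. By Theorem 1.7, $L_w$ is acyclic for $w\ge2$, hence equivariantly contractible. So the kernel has a contraction for $\mu$ which preserves the total number of vertices.

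Let $y$ be a cocycle in the kernel, and suppose its words have at most $N$ vertices in total. Its part of shortest length is $\mu$-closed. Subtracting a coboundary removes this part and introduces only longer words, still with at most $N$ vertices. Such words have length at most $N$. So the process ends, and $y$ is a coboundary. ∎

## 3. The decorated graph complex of the tangent bundle

### 3.1 Deformation to the tangent bundle

**Notation 3.1.** Let $T_V=(TM)^{\oplus V}/TM$ be the bundle of $V$-tuples of tangent vectors modulo translation. It is the normal bundle of the diagonal in $M_V$. Let
$$X_V=\big(T_V\times\{0\}\big)\ \sqcup\ \big(M_V\times(0,1]\big)$$
be the deformation to the normal cone [Con, Section II.5].

In a chart of $M$, after choosing $v_0\in V$, the coordinates near $t=0$ are $(x,(u_v),t)$ with $u_{v_0}=0$. For $t>0$ they represent the point $((x+tu_v)_v,t)$.

A map $V'\to V$ induces a smooth map $X_V\to X_{V'}$. For an inclusion it is a submersion. Its fibers are powers of $\widetilde M$ when $t>0$ and powers of $T_xM$ when $t=0$. Moreover, $X_V$ is the fiber product of copies of $X_2$ along the edges of any tree with vertex set $V$.

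The map $(x,u,t)\mapsto(\exp_x(-tu/2),\exp_x(tu/2),t)$ extends to an open embedding of $\{|u|<2\}\times[0,1]$ into $X_2$. In these coordinates put $\omega_X=\rho(|u|)\psi$. This form has compact support on the blow-up of the diagonal, and $d\omega_X$ is smooth on $X_2$. It restricts to $\omega_M$ at $t=1$. We write $\omega_T$ for its restriction to $T_2=TM$. In each setting, $\tau$ denotes the differential of the propagator.

**Definition 3.2.** Let $\mathcal C(X)$ and $\mathcal C(T)$ be the spans of connected graphs with at most $m$ edges, decorated by forms on $X_V$ and on $T_V$ respectively. Define $\mathcal D_1$ on them by the same four operations as before: the exterior derivative, contraction of an edge, replacement of a non-bridge by $\tau$, and pruning. Pruning now uses $\omega_X$ or $\omega_T$, and integrates along the fibers of $X_V\to X_{V'}$ or $T_V\to T_{V'}$.

The pruning integrands are properly supported, by the description of $X_V$ as a fiber product. They are smooth on the fiberwise Fulton–MacPherson blow-up. So $\mathcal D_1$ is well defined and commutes with restriction to $t=0$ and to $t=1$.

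Over $t>0$, Sections 2.2 and 2.3 apply with the extra parameter $t$, the augmentation taking values in $\Omega((0,1])$. Hence $\mathcal D_1^2=0$ over $t>0$, and by continuity on all of $\mathcal C(X)$. The restriction $\mathcal C(X)\to\mathcal C(T)$ is onto, so $\mathcal D_1^2=0$ on $\mathcal C(T)$ as well.

The next theorem is where the acyclicity of the decorations is used. It is our counterpart of Yoshioka's comparison between decorated and plain graphs.

**Theorem 3.3.** The restrictions $\mathcal C(T)\leftarrow\mathcal C(X)\to\mathcal C(M)$ are surjective quasi-isomorphisms.

*Proof.* The manifold $X_V$ has boundary $T_V\sqcup M_V$, so restriction of forms to either part is onto. Its interior is $M_V\times(0,1)$. Thus the diagonal $M\times[0,1]\to X_V$ is a homotopy equivalence. So are the diagonals of $T_V$ and $M_V$. Hence both boundary inclusions are homotopy equivalences.

Filter the three complexes by the number of edges. The filtration is finite, and the differential on the associated graded is $\pm d$. Taking coinvariants by the finite automorphism groups of graphs is exact. So both restrictions are quasi-isomorphisms on the associated graded, and the theorem follows. ∎

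### 3.2 From plain graphs to decorated graphs

On $T_2=TM$ put $\beta=\psi-\omega_T=(1-\rho(|u|))\psi$. This is a smooth form, and
$$d\beta=e-\tau,\qquad d\psi=e .$$

**Definition 3.4.** Let $\Gamma$ be a connected graph with vertex set $V$ and at most $m$ edges. A *coloring* is a pair $(U,S)$, where $U\subset V$ is non-empty and $S$ is a set of edges with both ends in $U$. It is *connected* if the graph $(U,S)$ is connected. For an edge $f$, put
$$\theta_f=\begin{cases}o_f& f\in S,\\ \psi_f& f\text{ has no end in }U,\\ \beta_f&\text{otherwise,}\end{cases}\qquad\qquad \Xi(\Gamma;U,S)=\int_{V\setminus U}\theta_{f_1}\cdots\theta_{f_l}.$$
This means that we move the symbols to the front and integrate the remaining form along the fibers of $T_V\to T_U$. The result is the graph $(U,S)$ with a decoration. Define
$$\Xi(\Gamma)=\sum_{(U,S)\text{ connected}}\Xi(\Gamma;U,S)\ \in\ \mathcal C(T).$$

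To see that the integral converges, take one point of $U$ as the origin. Compactify the configuration space of $V\setminus U$ in $T_xM$, including the faces at infinity. The forms $\psi_f$ extend smoothly. So does $\beta_f$, since one of its ends lies in $U$ and stays bounded. Hence the decoration is a smooth form on $T_U$.

**Proposition 3.5.** For $\Gamma\in G^{\ge2}$ with at most $m$ edges,
$$\mathcal D_1\Xi(\Gamma)=\Xi(\partial\Gamma)+e\wedge\Xi(\delta\Gamma).$$

*Proof.* We compute the exterior derivative of each decoration by Stokes' formula. A term in which the factor of the $i$-th edge is replaced or removed carries the sign $(-1)^{i-1}$. The terms of $\mathcal D_1\Xi(\Gamma;U,S)$ are of seven kinds:

- (a) an edge of $S$ is contracted;
- (b) a non-bridge of $(U,S)$ is replaced by $\tau$;
- (c) one side of a bridge of $(U,S)$ is pruned;
- (d) an edge $f\notin S$ with both ends in $U$ is replaced by $-\tau$;
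- (e) an edge with exactly one end in $U$ is replaced by $-\tau$;
- (f) an edge $f\notin S$ is replaced by the form $e$;
- (g) the integral is taken over a boundary face.

*The terms (b) and (d) cancel.* The term (d) for $(U,S)$ and $f$ is the negative of the term (b) for $(U,S\cup\{f\})$ and $f$.

*The terms (c) and (e) cancel.* Take a term (e), and let $w\notin U$ be the other end of its edge $f$. Substitute $\psi=\omega_T+\beta$ on all edges inside $V\setminus U$ and expand. Group the summands according to the component $(C,S_C)$ of $w$ in the subgraph formed by the $\omega_T$-edges.

Within one group, the edges of $S_C$ carry $\omega_T$. The other edges meeting $C$, except $f$, carry $\beta$. The edges inside $V\setminus(U\cup C)$ sum back to $\psi$. This is the negative of the term obtained by pruning $C$ in the connected coloring
$$(U\cup C,\ S\cup\{f\}\cup S_C).$$
Every term (c) arises exactly once in this way. Fubini's theorem applies, because $\omega_T$ and $\beta$ are bounded multiples of $\psi$.

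*The terms (f) give $e\wedge\Xi(\delta\Gamma)$.* If $f$ is not a bridge of $\Gamma$, the connected colorings of $\Gamma$ with $f\notin S$ are exactly the connected colorings of $\Gamma\setminus f$.

If $f$ is a bridge of $\Gamma$, one component of $\Gamma\setminus f$ misses $U$. The integrand is then pulled back from the quotient by the translations of that component. So the integral is zero.

*The terms (a) and (g) give $\Xi(\partial\Gamma)$.* On a boundary face, a subset $Y\subset V\setminus U$ either collapses or escapes to infinity. Such a face contributes a factor $z_\psi(\gamma)$. In the first case, $\gamma$ is the subgraph spanned by $Y$. In the second case, $\gamma$ is obtained from $\Gamma$ by collapsing $V\setminus Y$ to a vertex, and the factor is zero if this creates a double edge.

In the second case $\gamma$ is not a single edge, since $\Gamma$ has no univalent vertex. By Lemma 1.4(1), only the collapse of a single edge $f$ inside $V\setminus U$ contributes.

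These faces give the connected colorings of $\Gamma/f$ whose new vertex lies outside $U$. The terms (a) give those whose new vertex lies in $U$. If $\Gamma/f$ has a double edge, exchanging its two edges shows that the sum over its colorings is zero. ∎

**Corollary 3.6.** Let $W$ be a graph cocycle of degree $j$ with at most $m$ edges. Assume that $\chi(M)=0$ or that $\delta W$ is exact. Then there is a cocycle $x\in\mathcal C(X)$ of degree $j$ whose restriction to $t=0$ agrees with $\Xi(W)$ on the fibers over $p$.

*Proof.* The complex $\mathcal C(T)$ is a dg module over $\Omega(M)$, and the product of $e$ with any form of positive degree on $M$ is zero.

If $\delta W=\partial W'$ with $W'\in G^{\ge2}$, we may assume that $W'$ has as many edges as $W$. Put
$$x_0=\Xi(W)-e\wedge\Xi(W').$$
If $\chi(M)=0$, write $e=d\xi$ and put
$$x_0=\Xi(W)-\xi\wedge\Xi(\delta W).$$
In both cases $\mathcal D_1x_0=0$ by Proposition 3.5; in the second we use $\partial\delta W=0$. The forms $e$ and $\xi$ restrict to zero on the fibers over $p$. By Theorem 3.3, $x_0$ lifts to a cocycle of $\mathcal C(X)$. ∎

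We write $x_1\in\mathcal C(M)$ for the restriction of $x$ to $t=1$. By Proposition 2.8, we can choose a cocycle
$$c_W\in\mathrm{Harr}(\overline A)$$
of degree $j-1$ which projects to $s\,x_1$.

## 4. The modified integrals of bundles supported in a disc

We keep $W$, $x$ and $c_W$ as above. Our aim is to show that the iterated integral of $c_W$ recovers $K_W$.

### 4.1 Restriction to a ball

Identify the Euclidean ball around $p$ with a ball around the origin of $\mathbb R^n=T_pM$. For $0\le l\le m$, let $Q_l$ be the closed ball of radius $l+3$. A lift of the ball to $\widetilde M$ embeds $Q_l^V$ in $M_V$.

**Definition 4.1.** Define $\overline A(Q)$ and $\mathcal C(Q)$ like $\overline A$ and $\mathcal C(M)$, with $Q_l^V$ in place of $M_V$ for a component with $l$ edges and vertex set $V$.

Restriction of decorations is a surjection $\overline A\to\overline A(Q)$, and $\mathcal D$ descends to the quotient. To check this, suppose pruning takes a graph with $l$ edges to one with $l'$ edges. The forms $\omega_M$ and $\tau$ vanish on pairs of points at distance at least $1$. So the pruned vertices lie within distance $l-l'$ of the remaining ones, and only the values of the decoration on $Q_l^V$ are used. For the same reason, only one sheet contributes when a bridge is deleted.

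Thus $\mathcal D$ is given on $\overline A(Q)$ by the Euclidean formulas. Proposition 2.8 holds for $\overline A(Q)$, with the same proof.

Pulling back along $Q_l^V\to(T_V)_p$ gives a map $\mathcal C(T)\to\mathcal C(Q)$. We denote all of these restrictions by $(\,\cdot\,)|_Q$.

**Lemma 4.2.** The cocycles $x_1|_Q$ and $\Xi(W)|_Q$ are cohomologous in $\mathcal C(Q)$.

*Proof.* The map $((u_v),t)\mapsto((tu_v)_v,t)$ extends smoothly to $Q_l^V\times[0,1]\to X_V$. At $t=0$ it is the map to $(T_V)_p$.

It pulls $\omega_X$ back to the Euclidean form $\rho(|u_v-u_w|)\,\psi_0(u_v-u_w)$, which does not involve $t$ or $dt$. It also identifies the domains of the pruning integrals. So it induces a cochain map
$$\mathcal C(X)\to\mathcal C(Q)\otimes\Omega([0,1]).$$
The image of $x$ is a cocycle. It restricts to $\Xi(W)|_Q$ at $t=0$ and to $x_1|_Q$ at $t=1$. Integration over $[0,1]$ gives a primitive of the difference. ∎

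On $\mathbb R^n$ we may also use colorings which are not connected. Put
$$\widehat\Xi(\Gamma)=\sum_{\text{all }(U,S)}\Xi(\Gamma;U,S)|_Q\ \in\ \overline A(Q).$$
Its connected part is $\Xi(\Gamma)|_Q$.

**Lemma 4.3.** We have $\mathcal D\,\widehat\Xi(W)=0$.

*Proof.* Repeat the proof of Proposition 3.5, with $e=0$ and with all colorings. The terms (b) now include the deletion of a bridge of $(U,S)$, since $\mathcal D$ retains disconnected graphs. These new terms cancel the terms (d) whose edge joins two different components of $(U,S)$.

The cancellation of (c) and (e), and the computation of (a) and (g), are unchanged. There are no terms (f). Hence $\mathcal D\,\widehat\Xi(W)=\widehat\Xi(\partial W)=0$. ∎

### 4.2 Comparison with Kontsevich's classes

Let $\sigma$ be a framed disc bundle over $S^j$. Replace the unit ball around $p$ by the fibers of $\sigma$ to obtain an $M$-bundle $E_\sigma\to S^j$.

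By convexity, there is a smooth map from the total space of $\sigma$ to the unit ball which is the identity near the boundary and over $b_0$. Extend it by the identity to $h:E_\sigma\to M$.

The framing, together with the identity outside the ball, gives an isomorphism $T^vE_\sigma\cong h^*TM$. Let $\psi_\sigma$ be the pullback of $\psi$ under this isomorphism. It is $m$-admissible by Lemma 1.4(1).

Let $O\subset E_\sigma$ be the part lying over the open ball of radius $3$. Regard $O\times_{S^j}O$ as a subset of $(E_\sigma)_2$ by using the same lift for both points. Outside this subset, $\omega_M$ and $\tau$ vanish whenever one of the points lies over the unit ball. So $\omega_M$ makes sense there as a form on $\overline C_2(E_\sigma)$, and its differential is $h^*\tau$.

**Lemma 4.4.** There is a propagator $\omega$ for $(E_\sigma,h)$ with boundary value $\psi_\sigma$ which is standard over $b_0$ and equals $\omega_M$ outside a compact subset of $O\times_{S^j}O$.

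*Proof.* Choose a form $\omega'$ which satisfies these three conditions. Then $d\omega'-h^*\tau$ is closed and is compactly supported over $O\times_{S^j}O$. It restricts to zero over $b_0$. It also restricts to zero on the boundary sphere bundle, because the metric is flat on the ball.

So it defines a class in $H^n_c(\mathbb R^j\times\mathbb R^n\times(\mathbb R^n\setminus0))$, and this group is zero. Subtract a primitive with the same support and vanishing properties, and symmetrize. ∎

From now on $E_\sigma$ carries this marking.

**Proposition 4.5.** The map $\overline I$ of $E_\sigma$ factors through $\overline A(Q)$, and
$$\int_{S^j}\overline I(\widehat\Xi(W))=K_W(\sigma).$$

*Proof.* Let $S$ be a connected graph with $l$ edges and vertex set $V$. Consider a configuration outside $Q_l^V$ at which the product of the propagators is non-zero. An edge whose ends are not in a common lift of $O$ has length less than $1$. By following paths in $S$, we see that no edge has both ends in a common lift of $O$, and that no vertex lies over the unit ball. So the integrands for $E_\sigma$ and for the trivial bundle agree at this configuration.

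Consequently $\overline I(S,\phi)=I(S,\phi)-\varepsilon(S,\phi)$ is a difference of two integrals over the configurations lying over $Q_l^V$. This also holds with parameters, and it proves the first assertion.

Now regard $h$ and $\omega$ as data on the $\mathbb R^n$-bundle $\mathcal E$, Euclidean outside $O$. Put
$$\omega^\infty=\omega+h^*\beta .$$
This form is closed, because $d\beta=-\tau$ on $\mathbb R^n$. Along the diagonal its boundary value is given by the framing, because $\beta$ vanishes near the diagonal. Outside a compact set it is the pullback of $\psi_0$ by the direction of $h(y)-h(x)$. So $\omega^\infty$ is a Kontsevich propagator.

For a graph $\Gamma$ of $W$, expand $\bigwedge_f\omega^\infty_f$ as a sum over the set $S$ of edges which carry $\omega$. Let $S_1,\dots,S_w$ be the components of the graph $(V,S)$, including isolated vertices. The summand for $S$ is obtained by applying the operators $I(S_i,\cdot)$, each in its own variables, to the product of the forms $\beta_f$ with $f\notin S$.

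Write each of these operators as $\overline I(S_i,\cdot)+\varepsilon(S_i,\cdot)$, with $\varepsilon$ the Euclidean integral, and expand again. Let $U$ be the set of vertices of the components on which $\overline I$ is used.

The vertices of $U$ are confined to a compact set, and the other vertices move in $\mathbb R^n$. On the edges joining two of the latter, the propagator and $\beta$ are bounded multiples of $\psi_0$. Hence all these integrals converge absolutely, and Fubini's theorem applies.

Fix $U$ and the part $S_U$ of $S$ inside $U$. Summing over the remaining part of $S$ restores $\psi_0$ on the edges inside $V\setminus U$. For $U\neq\emptyset$ the result is $\overline I(\Xi(\Gamma;U,S_U)|_Q)$. For $U=\emptyset$ it is a $j$-form pulled back from a point, so it is zero. Therefore
$$\int\omega^\infty_{f_1}\wedge\dots\wedge\omega^\infty_{f_l}=\overline I(\widehat\Xi(\Gamma)),$$
which proves the second assertion. ∎

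**Theorem 4.6.** Let $\gamma:S^{j-1}\times[0,1]\to S^j$ be a smooth family of loops at $b_0$ which has degree one. For the marked bundle $E_\sigma$,
$$\int_{S^{j-1}}J_\gamma(c_W)=\pm K_W(\sigma).$$

*Proof.* By Proposition 4.5, $J_\gamma$ factors through $\mathrm{Bar}(\overline A(Q))$. By Lemma 4.3, the one-letter word $[\widehat\Xi(W)]$ is a cocycle of $\mathrm{Harr}(\overline A(Q))$. It projects to $s\,\Xi(W)|_Q$.

The cocycle $c_W|_Q$ projects to $s\,x_1|_Q$, and the two projections are cohomologous by Lemma 4.2. By Proposition 2.8 for $\overline A(Q)$, the cocycles $c_W|_Q$ and $[\widehat\Xi(W)]$ are cohomologous. Hence
$$\int_{S^{j-1}}J_\gamma(c_W)=\int_{S^{j-1}}J_\gamma[\widehat\Xi(W)]=\pm\int_{S^j}\overline I(\widehat\Xi(W))=\pm K_W(\sigma).\qquad∎$$

## 5. Non-triviality in aspherical manifolds

Any two orientation-preserving embeddings of $D^n$ in the interior of a connected oriented $n$-manifold are isotopic. So the maps $\pi_*\mathrm{Diff}(D^n)\to\pi_*\mathrm{Diff}(M)$ below do not depend on the choice of such an embedding.

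### 5.1 Closed oriented manifolds

**Theorem 5.1 (Theorem 0.3).** Let $M$ be a closed oriented aspherical manifold of even dimension $n\ge4$. Let $W$ be a graph cocycle of degree $j$, and assume that $\chi(M)=0$ or that $\delta W$ is exact. If the image of $\sigma\in\pi_jB\mathrm{Diff}^{fr}(D^n)$ in $\pi_jB\mathrm{Diff}(M)$ has finite order, then $K_W(\sigma)=0$.

*Proof.* We may assume $W\ne0$, so that $j\ge2$. Let $m$ be the number of edges of the graphs of $W$. Construct $c_W$ as in Section 3.

Since $K_W$ is a homomorphism to $\mathbb R$, we are free to replace $\sigma$ by a non-zero multiple. So we may assume that $E_\sigma$ extends to a bundle $E\cong D^{j+1}\times M$. We extend the marking in three steps.

*The map $h$.* Over $S^j$ it defines a map from $S^j$ to the mapping space $\mathrm{Map}(M,M)$. Since $M$ is aspherical, the components of this space have no homotopy groups above degree one. As $j\ge2$, the map $h$ extends smoothly over $E$. The extension is a homotopy equivalence on each fiber.

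*The angular form.* By Lemma 1.2(2), there are two cases.

Suppose $W$ is a multiple of $K_4$, so that $m=6$. The form $\psi_\sigma$ comes from a metric connection on $T^vE_\sigma$. Extend the metric and the connection to $T^vE$. By Lemma 1.4(2), this gives an $m$-admissible extension of $\psi_\sigma$.

Otherwise $j>2n-5$. The obstruction to extending the isomorphism $T^vE_\sigma\cong h^*TM$ over $D^{j+1}$ lies in $\pi_j$ of the gauge group of $TM$. The groups $\pi_iSO(n)$ are finite for $i>2n-5$. By induction over the cells of $M$, this homotopy group of the gauge group is finite.

Pull everything back along a self-map of $(D^{j+1},S^j,b_0)$ of suitable non-zero degree. This replaces $\sigma$ by a multiple and kills the obstruction. The pullback of $\psi$ then extends $\psi_\sigma$, and it is $m$-admissible by Lemma 1.4(1).

*The propagator.* It extends by Lemma 2.3.

Let $\gamma$ be as in Theorem 4.6. Since $D^{j+1}$ is contractible, $\gamma$ extends to a smooth family of loops $D^j\times[0,1]\to D^{j+1}$ at $b_0$. The marking is standard over $b_0$. By Proposition 2.6 and Theorem 1.6, the form $J_\gamma(c_W)$ therefore extends to a closed $(j-1)$-form on $D^j$.

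Its integral over $S^{j-1}$ is zero by Stokes' formula. By Theorem 4.6, $K_W(\sigma)=0$. ∎

### 5.2 Compact manifolds

**Theorem 5.2 (Theorem 0.2).** Let $M$ be a compact aspherical smooth manifold of even dimension $n\ge4$. Assume that $M$ is orientable or that $k$ is even, and put $j=k(n-3)$. Then the image of $\pi_{j-1}\mathrm{Diff}(D^n)$ in $\pi_{j-1}\mathrm{Diff}(M)$ has rank at least $\dim\mathcal W_k$. It maps to zero in $\pi_{j-1}\mathrm{Homeo}(M)$.

*Proof.* The last assertion holds because $\mathrm{Homeo}(D^n)$ is contractible.

Put $r=\dim\mathcal W_k$. By Theorem 1.5, there are framed disc bundles $\sigma_1,\dots,\sigma_r$ such that the functionals $W\mapsto K_W(\sigma_i)$ on $\mathcal W_k$ are linearly independent. Let $\sigma$ be a non-trivial integer combination of them, and choose $W\in\mathcal W_k$ with $K_W(\sigma)\ne0$. It suffices to show that $\sigma$ has infinite order in $\pi_jB\mathrm{Diff}(M)$.

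Suppose first that $M$ is closed and orientable. Then the claim follows from Lemma 1.2(1) and Theorem 5.1.

Suppose next that $M$ is closed and non-orientable, so that $k$ is even. Lift diffeomorphisms to orientation-preserving diffeomorphisms of the orientation cover $\widehat M$. The disc lifts to two discs with opposite orientations. Hence the image of $\sigma$ in $\pi_jB\mathrm{Diff}(\widehat M)$ is that of $\sigma+\overline\sigma$, where $\overline\sigma$ is the mirror image of $\sigma$.

A reflection changes the sign of the propagator and preserves the orientation of the configuration space of $2k$ points. So
$$K_W(\overline\sigma)=(-1)^{3k}K_W(\sigma)=K_W(\sigma).$$
Thus $K_W(\sigma+\overline\sigma)\ne0$, and the first case applies to $\widehat M$.

Finally, suppose that $M$ has boundary. By Davis's reflection group trick [Dav], $M$ embeds smoothly in a closed aspherical $n$-manifold $N$. If $M$ is orientable, it lifts to the orientation cover of $N$, so we may take $N$ orientable. The map $\mathrm{Diff}(D^n)\to\mathrm{Diff}(N)$ factors through $\mathrm{Diff}(M)$. So the claim for $M$ follows from the claim for $N$. ∎

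**Corollary 5.3 (Theorem 0.1).** Every compact aspherical smooth 4-manifold has an exotic element of infinite order in $\pi_1\mathrm{Diff}(M)$.

*Proof.* Take $n=4$ and $k=2$ in Theorem 5.2, and recall that $K_4$ is a non-zero element of $\mathcal W_2$. ∎

**Remark 5.4.** The last step in the proof of Theorem 5.2 shows more. The conclusion holds for every compact connected $n$-manifold which embeds in a compact aspherical $n$-manifold satisfying the hypothesis of the theorem.
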